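\documentclass[notitlepage, 12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\onto}{\twoheadrightarrow}
\def\phi{\varphi}
\newcommand{\subdemoinfo}[2]{\smallskip\noindent\textbf{#1:} \emph{#2}\quad}
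\numberwithin{equation}{section}

\begin{document}

\title{Supports of fundaments and the local Grothendieck conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete discrete valuation field
with an arbitrary perfect residue field of positive characteristic
is determined, functorially,
by its absolute Galois group with the ramification filtration.
\end{abstract}

\section*{Introduction}

One of the aims of anabelian geometry is
to read a field $K$ off its absolute Galois group $G_K$.
For finite extensions of $\Q_p$ the group alone does not suffice (\cite{JR}).
However, Mochizuki \cite{Mo} proved that every isomorphism
between two such groups that respects the upper ramification filtration
$(G_K^v)_{v \ge 0}$
comes from an isomorphism of fields.
Abrashkin (\cite{A2}, \cite{A3}) proved the same for the fields $\F_q((t))$.
This statement is known as the
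\emph{local analogue of the Grothendieck conjecture};
see \cite{Hy} for a version with solvable quotients of $G_K$.

These works assume that the residue field is finite,
so that the usual local class field theory is available.
The filtration, on the other hand, is classically defined
for every complete discrete valuation field with a perfect residue field.
The problem in this generality has been studied by Murotani
(\cite{Mu1}, \cite{Mu2}),
who recovered various invariants of $K$ and,
in mixed characteristic and under additional hypotheses,
the isomorphism class of $K$.
As far as we know, the general case has remained open.

Here we settle it.
Let $K$ and $L$ be complete discrete valuation fields
with perfect residue fields of positive characteristic.
We show (Theorem~\ref{main}) that
\emph{every continuous homomorphism $\alpha \colon G_L \to G_K$ such that
$\alpha(G_L^v) = G_K^v$ for all $v \ge 0$
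is induced by a unique embedding of the separable closures
that maps $K$ into $L$ and preserves the normalized valuation.}
Here $\alpha$ need be neither injective nor open.
In particular, the filtered group $G_K$ determines $K$.
In fact, its maximal $3$-step solvable quotient already does
(Theorem~\ref{three step}),
and in characteristic $p$ so does a pro-$p$ quotient of nilpotency class $2$
(Theorem~\ref{two step}).
Nothing of the kind holds in residue characteristic $0$,
where $G_{k((t))} \cong \hat\Z$ for all algebraically closed $k$.
We do not treat imperfect residue fields.

We use the language of Haran's theory of \emph{fundaments} \cite{Ha}.
That theory cuts an epimorphism of profinite groups into layers,
each of them a fiber product of indecomposable epimorphisms,
and describes a layer by invariants of two kinds:
\emph{multiplicities}, which are cardinalities,
and \emph{supports}, which are subspaces of second cohomology groups.
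Let $K = k((t))$ be of characteristic $p$ and let
$$
N \onto Q \onto 1
$$
be the first two layers of the maximal pro-$p$ quotient of $G_K$.
Dividing out the ramification beyond $v$
we obtain a family of fundamental epimorphisms
$\pi_v \colon N/N^{v+} \onto Q/Q^{v+}$.
The filtered group $Q$ is described by cardinalities alone,
and does not determine $K$ (Example~\ref{one step}).
But the supports of the $\pi_v$ contain the multiplication of $K$.

For instance, let $\chi_f$ be the character of the equation $x^p - x = f$.
Let $i,j$ be large integers, close to each other and prime to $p$,
whose sum is divisible by $p$, and let $a,b,a',b' \in k$.
Then
$$
\chi_{at^{-i}} \cup \chi_{bt^{-j}} - \chi_{a't^{-i}} \cup \chi_{b't^{-j}}
$$
lies in the support of $\pi_v$ for some $v < i+j$
if and only if $ab = a'b'$.

After the preparations of Sections~\ref{sec filtered} and~\ref{sec supports},
we prove in Section~\ref{sec computation}
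the formula behind this example.
It yields perfect pairings over arbitrarily long truncations
of the valuation ring of $K$.
Section~\ref{sec multiplication} extracts the ring from these pairings,
and Section~\ref{sec mixed} passes to characteristic $0$.

Several ingredients go back to other authors.
The idea of finding the field in the ramification of its nilpotent extensions,
and of reaching characteristic $0$ through fields of norms, is Abrashkin's.
His description of the filtration (\cite{A1})
contains, for odd $p$, much finer information than our
Proposition~\ref{formula}, which we prove directly for all $p$.
Lemma~\ref{Malcev} is a form of Mal'cev's recovery of a ring
from its Heisenberg group (\cite{Mal}).
Lemma~\ref{untilt} is a variant of the fact that
the Fargues--Fontaine curve of a $p$-adic field
has only one Galois invariant closed point (\cite[Chapter 10]{FF}).

\bigskip

The following conventions are in force below.

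A \textbf{local field} is a complete discrete valuation field $K$
whose residue field is perfect, of characteristic $p > 0$.
We write $O_K$ for its valuation ring,
$\ord = \ord_K$ for its valuation with value group $\Z$,
and $K^s$ for a separable closure.
The \textbf{degree} of $f \in K$ is the order of its pole,
$\deg f = -\ord f$.
Isomorphisms of local fields preserve the valuations.

Subgroups of profinite groups are closed,
and homomorphisms and cochains are continuous.
All groups act trivially on $\F_p$.

\section{Filtered homomorphisms}\label{sec filtered}

Let $K$ and $L$ be local fields.
For a quotient $H$ of $G_K$ and a real $v \ge 0$
let $H^v$ be the image in $H$ of the ramification group $G_K^v$
in the upper numbering.
Thus $H^0$ is the inertia group.
Let $H^{v+}$ be the closure of $\bigcup_{w > v} H^w$.

\begin{Definition}\label{filtered}
(a)
A homomorphism $\alpha \colon H_L \to H_K$
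from a quotient of $G_L$ to a quotient of $G_K$
is \textbf{filtered} if $\alpha(H_L^v) = H_K^v$ for every $v \ge 0$.
By compactness, then also $\alpha(H_L^{v+}) = H_K^{v+}$.

(b)
An embedding of fields $\sigma \colon K^s \to L^s$ is \textbf{admissible}
if $\sigma(K) \subseteq L$ and $\ord_L \circ \sigma = \ord_K$ on $K$.
It induces a homomorphism $\sigma^* \colon G_L \to G_K$, defined by
$\sigma \circ \sigma^*(\gamma) = \gamma \circ \sigma$.
\end{Definition}

\begin{Remark}\label{ramification}
We recall some classical facts.

(a)
Let $E/K$ be a Galois extension with group $\Delta$
such that every $\Delta^w$ is open.
Its \textbf{Herbrand function}
$\psi(v) = \int_0^v (\Delta^0 : \Delta^w)\,dw$
is an increasing bijection of $[0,\infty)$ onto itself.
If $E/K$ is finite, then (\cite[Chapter IV]{Se})
\begin{equation}\label{Herbrand}
G_E^{\psi(v)} = G_K^v \cap G_E, \qquad v \ge 0.
\end{equation}

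(b)
If $K$ has characteristic $0$,
the break of a ramified cyclic extension of degree $p$
is at most $p \ord_K(p)/(p-1)$.
In characteristic $p$ these breaks are unbounded.

(c)
Let $u_1 < u_2 < \cdots$ be the upper breaks of a ramified $\Z_p$-extension of $K$.
In characteristic $0$ we have $u_{i+1} = u_i + \ord_K(p)$ for all large $i$.
In characteristic $p$ we have $u_{i+1} \ge p u_i$ for all $i$.
For (b) and (c) see \cite{Mar}.
\end{Remark}

\begin{Lemma}\label{easy direction}
If $\sigma$ is admissible, then $\sigma^*$ is filtered.
\end{Lemma}

\begin{proof}
Identify $K^s$ with its image.
Let $E/K$ be a finite Galois extension,
$E_0$ its maximal unramified subextension,
and $\varpi$ a uniformizer of $E$.
Then $LE_0/L$ is unramified, and
the minimal polynomial of $\varpi$ over $E_0$
is still Eisenstein over $LE_0$.
So $\varpi$ is a uniformizer of $LE$,
and the restriction identifies the inertia groups of $LE/L$ and $E/K$,
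preserving the numbers $\ord(\gamma\varpi - \varpi)$.
These numbers determine the filtrations.
Now take the limit over $E$.
\end{proof}

\begin{Lemma}\label{restriction}
Let $\alpha \colon H_L \to H_K$ be filtered,
let $U_K$ be a normal subgroup of $H_K$, and put $U_L = \alpha^{-1}(U_K)$.
Let $K_1$ and $L_1$ be the fixed fields of $U_K$ and $U_L$.
\begin{itemize}
\item[(a)]
The injection $\Gal(L_1/L) \to \Gal(K_1/K)$ induced by $\alpha$
maps $\Gal(L_1/L)^v$ onto $\Gal(K_1/K)^v$,
and $\alpha(H_L^v \cap U_L) = H_K^v \cap U_K$, for every $v \ge 0$.
\item[(b)]
If $H_L = G_L$, $H_K = G_K$, and $K_1/K$ is finite,
then $L_1/L$ and $K_1/K$ have the same ramification index,
and the restriction $G_{L_1} \to G_{K_1}$ of $\alpha$ is filtered.
\end{itemize}
\end{Lemma}

\begin{proof}
Assertion (a) is immediate from the definitions.
It shows that the two extensions have isomorphic inertia groups
and the same Herbrand function.
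So (b) follows from \eqref{Herbrand}.
\end{proof}

\begin{Lemma}\label{characteristic}
Suppose there is a filtered homomorphism
$\alpha \colon G_L^{\mathrm{ab}} \to G_K^{\mathrm{ab}}$.
Then $K$ and $L$ have the same residue characteristic $p$
and the same characteristic.
If the latter is $0$, then $\ord_K(p) = \ord_L(p)$.
\end{Lemma}

\begin{proof}
Let $p$ be the residue characteristic of $K$.
The wild inertia group $(G_K^{\mathrm{ab}})^{0+}$ is a nontrivial pro-$p$ group
and a quotient of $(G_L^{\mathrm{ab}})^{0+}$.
Hence $p$ is also the residue characteristic of $L$.

Composition with $\alpha$ does not change the breaks
of a homomorphism into $\F_p$ or $\Z_p$.
So if $K$ has characteristic $p$, then so has $L$,
by Remark~\ref{ramification}(b).
If $K$ has characteristic $0$,
apply Remark~\ref{ramification}(c)
to the cyclotomic $\Z_p$-extension of $K$
and to the corresponding $\Z_p$-extension of $L$.
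\end{proof}

\section{Supports}\label{sec supports}

Let $\pi \colon H \onto \bar H$ be an epimorphism
whose kernel $B$ is central and killed by $p$.
In the terminology of \cite{Ha}, $\pi$ is fundamental.
It is a fiber product of extensions of $\bar H$ by $\F_p$,
and it is classified by the linear map
$$
\Hom(B,\F_p) \to H^2(\bar H,\F_p)
$$
that pushes out the extension $\pi$ along a character of $B$.
The dimension of the kernel of this map is the \textbf{multiplicity} of $\pi$,
and its image is the \textbf{support} $\supp(\pi)$
(\cite[Definition 8.3, Proposition 8.5, and Corollary 8.10]{Ha}).
Up to sign this map is the transgression.
Hence, by the five term exact sequence,
\begin{equation}\label{inflation}
\supp(\pi) = \Ker\big(H^2(\bar H,\F_p) \to H^2(H,\F_p)\big).
\end{equation}

\begin{Definition}\label{layers}
Let $K$ be a local field.

(a)
Let $M_1$ be the subgroup of $G_K$ generated by the commutators
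and the $p$-th powers.
Let $M_2$ be the subgroup generated by $[M_1,G_K]$
and the $p$-th powers of the elements of $M_1$.
Put $Q_K = G_K/M_1$ and $N_K = G_K/M_2$.
Since the chief factors of a pro-$p$ group are central of order $p$,
the maps $Q_K \onto 1$ and $N_K \onto Q_K$ are the first two fundaments
(\cite[Definition 9.1]{Ha})
of the maximal pro-$p$ quotient of $G_K$.

(b)
For $v \ge 0$ let $\supp_v(K)$ be the support of
$\pi_v \colon N_K/N_K^{v+} \onto Q_K/Q_K^{v+}$.

(c)
Put $X(K) = \Hom(G_K,\F_p) = \Hom(N_K,\F_p)$.
The \textbf{Swan conductor} $\sw \chi$ of $\chi \in X(K)$
is the least $v \ge 0$ such that $\chi$ vanishes on $G_K^{v+}$.
Put
$$
X_v(K) = \{\chi \in X(K) \mid \sw \chi \le v\} = H^1(Q_K/Q_K^{v+},\F_p).
$$

(d)
A \textbf{primitive} of a finite family $(\chi_l,\chi'_l)_l$
of pairs in $X(K)$
is a continuous function $c \colon G_K \to \F_p$ such that
\begin{equation}\label{primitive}
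c(\gamma\gamma') = c(\gamma) + c(\gamma') + \sum_l \chi_l(\gamma)\chi'_l(\gamma'),
\qquad \gamma,\gamma' \in G_K.
\end{equation}
\end{Definition}

\begin{Lemma}\label{primitives}
Let $(\chi_l,\chi'_l)_l$ be a finite family of pairs in $X_v(K)$.
\begin{itemize}
\item[(a)]
A primitive $c$ of the family factors through $N_K$,
and the set of all its primitives is $c + X(K)$.
\item[(b)]
$\sum_l \chi_l \cup \chi'_l \in \supp_v(K)$
if and only if some primitive vanishes on $G_K^{v+}$.
\item[(c)]
Let $\beta \colon N_L \to N_K$ be filtered.
Then $\beta^* \colon X(K) \to X(L)$ preserves Swan conductors.
If $c$ is a primitive of $(\chi_l,\chi'_l)_l$,
then $c \circ \beta$ is a primitive of $(\beta^*\chi_l,\beta^*\chi'_l)_l$,
and, for every $w$, it vanishes on $G_L^{w+}$
if and only if $c$ vanishes on $G_K^{w+}$.
In particular,
$$
\sum_l \chi_l \cup \chi'_l \in \supp_v(K)
\quad \Longrightarrow \quad
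\sum_l \beta^*\chi_l \cup \beta^*\chi'_l \in \supp_v(L).
$$
\end{itemize}
\end{Lemma}

\begin{proof}
(a)
By \eqref{primitive},
$c(\gamma\mu) = c(\gamma) + c(\mu) = c(\mu\gamma)$
for $\gamma \in G_K$ and $\mu \in M_1$.
So $c|_{M_1}$ is a homomorphism, invariant under conjugation by $G_K$.
Hence $c$ vanishes on $M_2$ and is constant on its cosets.
The second assertion is clear.

(b)
By \eqref{inflation}, the class is in the support
if and only if some primitive factors through $N_K/N_K^{v+}$.
A primitive $c$ satisfies $c(\gamma\mu) = c(\gamma) + c(\mu)$
for all $\mu \in G_K^{v+}$.
So, by (a), it factors through this group
if and only if it vanishes on $G_K^{v+}$.

(c)
This follows from $\beta(N_L^{w+}) = N_K^{w+}$ and from (b).
\end{proof}

For epimorphisms the last implication is an instance of
\cite[Corollary 8.9(b)]{Ha}.

\section{Supports in characteristic $p$}\label{sec computation}

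In this section $K = k((t))$, where $k$ is a perfect field of characteristic $p$.
The differentials of $K$ form a one-dimensional vector space over $K$.
We put $\deg(a\,dt/t) = \deg a$.
This does not depend on the uniformizer $t$,
and $\deg df \le \deg f$ for all $f \in K$.

\begin{Remark}\label{AS}
For $f \in K$ define $\chi_f \in X(K)$ by $\chi_f(\gamma) = \gamma x - x$,
where $x^p - x = f$.
Then $f \mapsto \chi_f$ is an additive map onto $X(K)$,
we have $\chi_{f^p} = \chi_f$,
and $\chi_f = 0$ if $\deg f < 0$.

Call $f$ \textbf{reduced} if all the nonzero exponents
in its Laurent expansion are prime to $p$.
By the above, every $\chi_f$ is the character of a reduced element
of degree at most $\deg f$.
For a reduced $f$ we have (\cite[Chapter IV, \S2, Exercise 5]{Se})
$$
\sw \chi_f = \max(0,\deg f) = \max(0,\deg df).
$$
Therefore $X_v(K) = \{\chi_f \mid \deg f \le v\}$,
and a positive Swan conductor is an integer prime to $p$.
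\end{Remark}

\begin{Lemma}\label{Swan}
Let $s \ge 0$ and let $u \in K$ with $\deg u \le ps$.
Then $\sw \chi_u \le s$ if and only if $\deg du \le s$.
\end{Lemma}

\begin{proof}
Write $u = u_0 + w^p$, where all exponents in $u_0$ are prime to $p$.
Then $du = du_0$ and $\deg w \le s$.
So $\chi_u = \chi_{u_0} + \chi_w$ with $\chi_w \in X_s(K)$,
and $\sw \chi_{u_0} = \max(0,\deg du)$.
\end{proof}

Let $E/K$ be a finite Galois extension with ramification index $e$.
Besides the degree $\deg_E$ of the local field $E$
we use the extension of the degree of $K$, given by
$\deg_K a = \deg_K(a\,dt/t) = \frac{1}{e}\deg_E a$, for $a \in E$.

\begin{Lemma}\label{different}
There is an integer $\delta \ge 0$ such that
\begin{itemize}
\item[(a)]
$\deg_E \omega = e \deg_K \omega - \delta$ for every differential $\omega$ of $E$;
\item[(b)]
if $G_K^{m+} \le G_E$, then $\delta \le em$ and
$G_K^{v+} = G_E^{(ev - \delta)+}$ for every $v \ge m$.
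\end{itemize}
\end{Lemma}

\begin{proof}
Let $\Delta_i$ be the lower ramification groups of $E/K$
and put $\delta = \sum_{i \ge 1} (|\Delta_i| - 1)$.

(a)
Let $\varpi$ be a uniformizer of $E$.
Then $dt/d\varpi$ generates the different of $E/K$,
whose exponent is $\delta + e - 1$ (\cite[Chapter IV, Proposition 4]{Se}).
Hence $\deg_E(dt/t) = -\delta$.

(b)
For large integers $u$ we have
$\psi^{-1}(u) = \frac{1}{e}\sum_{i=1}^u |\Delta_i| = (u + \delta)/e$.
As $\psi$ is linear on $[m,\infty)$,
it follows that $\psi(v) = ev - \delta$ there.
Now use $\psi(m) \ge 0$ and \eqref{Herbrand}.
\end{proof}

The next result is the only ramification computation that we need.

\begin{Proposition}\label{formula}
Let $m$ be a positive multiple of $p$ and let $7m/4 \le v \le 2m$.
Let $(g_l,f_l)_l$ be a finite family of pairs of elements of $K$
of degree at most $m$, and put $\omega = \sum_l g_l\,df_l$.
\begin{itemize}
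\item[(a)]
The family $(\chi_{g_l},\chi_{f_l})_l$ has a primitive $c$,
independent of $v$,
such that for every $h \in K$ of degree at most $2m$
$$
c + \chi_h \textnormal{ vanishes on } G_K^{v+}
\quad \Longleftrightarrow \quad
\deg(\omega - dh) \le v.
$$
\item[(b)]
$\sum_l \chi_{g_l} \cup \chi_{f_l} \in \supp_v(K)$
if and only if $\deg(\omega - dh) \le v$ for some $h \in K$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $j$ run through the integers with $m - p < j \le m$.
Choose elements of $K^s$ such that
$$
x_l^p - x_l = f_l, \qquad y_l^p - y_l = g_l, \qquad w_j^p - w_j = t^{-j},
$$
and let $E$ be the field that they generate over $K$.
Then $E/K$ is a finite Galois extension and $G_K^{m+} \le G_E$.
We have $\deg_K x_l, \deg_K w_j \le m/p \le m/2$,
and $dx_l = -df_l$, $dw_j = -d(t^{-j})$.

\subdemoinfo{Part A}{The primitive.}
Put $u = \sum_l g_l x_l$, choose $z$ with $z^p - z = u$, and let
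$$
c(\gamma) = \gamma z - z - \sum_l \chi_{f_l}(\gamma)\, y_l,
\qquad \gamma \in G_K.
$$
Then $c(\gamma)^p - c(\gamma) = \gamma u - u - \sum_l \chi_{f_l}(\gamma) g_l = 0$,
so $c(\gamma) \in \F_p$.
Applying $\gamma$ to the equation that defines $c(\gamma')$ we get
$c(\gamma\gamma') = c(\gamma) + c(\gamma') +
\sum_l \chi_{g_l}(\gamma)\chi_{f_l}(\gamma')$.
Thus $c$ is a primitive.
Its restriction to $G_E$ is $\chi_u \in X(E)$.
Moreover, $du + \omega = \sum_l x_l\,dg_l$, so
\begin{equation}\label{u}
\deg_K u \le 3m/2, \qquad \deg_K(du + \omega) \le 3m/2.
\end{equation}

\subdemoinfo{Part B}{Lowering the degree of $h$.}
Let $\deg h \le 2m$ and write $h = \sum_j t^{-j} a_j^p$ with $a_j \in K$.
The degrees of the nonzero summands are distinct modulo $p$,
hence $j + p \deg a_j \le 2m$ for every $j$.
As $j > m - p$ and $p$ divides $m$, this gives $\deg a_j \le m/p$.
Put
$$
\tilde h = \sum_j w_j (a_j - a_j^p) \in E.
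$$
Then $h - \tilde h = \sum_j \big((w_j a_j)^p - w_j a_j\big)$,
so the restriction of $\chi_h$ to $G_E$ is $\chi_{\tilde h}$.
Furthermore,
$d\tilde h - dh = \sum_j \big(w_j\,da_j - a_j\,d(t^{-j})\big)$.
Therefore
\begin{equation}\label{h}
\deg_K \tilde h \le 3m/2, \qquad \deg_K(d\tilde h - dh) \le 3m/2.
\end{equation}

\subdemoinfo{Part C}{Proof of (a).}
With $e$ and $\delta$ as in Lemma~\ref{different}, put $s = ev - \delta$.
Then $s \ge e(v - m) \ge 3em/4$.
By \eqref{u} and \eqref{h},
$\deg_E(u + \tilde h) \le 3em/2 \le ps$,
so Lemma~\ref{Swan} applies to $u + \tilde h \in E$.
Hence $c + \chi_h$ vanishes on $G_K^{v+} = G_E^{s+}$
if and only if $\deg_E d(u + \tilde h) \le s$,
that is, $\deg_K d(u + \tilde h) \le v$.
As $3m/2 \le v$, by \eqref{u} and \eqref{h}
this is equivalent to $\deg(\omega - dh) \le v$.

\subdemoinfo{Part D}{Proof of (b).}
We have $\deg \omega \le 2m$.
So, by (a) with $h = 0$ and with $2m$ in place of $v$,
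the primitive $c$ vanishes on $G_K^{2m+}$.

Suppose that the class is in the support.
By Lemma~\ref{primitives}
there is $\chi \in X(K)$ such that $c + \chi$ vanishes on $G_K^{v+}$.
Then $\chi$ vanishes on $G_K^{2m+}$,
so $\chi = \chi_h$ with $\deg h \le 2m$.
By (a), $\deg(\omega - dh) \le v$.

Conversely, if $\deg(\omega - dh) \le v$, then $\deg dh \le 2m$.
After deleting from $h$ the terms with exponents divisible by $p$
we have $\deg h \le 2m$.
Now apply (a) and Lemma~\ref{primitives}(b).
\end{proof}

\begin{Construction}\label{coordinates}
Let $r \ge 1$ and $n \ge 2r$ be integers and put $R_r(K) = O_K/t^r O_K$.
If $\deg f \le pn$, then
$$
df = \sum_{i=1}^{p-1} a_i^p \, d(t^{i - pn})
$$
with unique $a_i \in O_K$.
The map $f \mapsto (a_i)_i$ is additive and onto $O_K^{p-1}$.
By Lemma~\ref{Swan}, $\chi_f \in X_{p(n-r)}(K)$
if and only if $\deg df \le p(n-r)$,
that is, if and only if all $a_i$ are divisible by $t^r$.
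So $\chi_f \mapsto (a_i)_i$ defines an isomorphism of additive groups
\begin{equation}\label{coordinate map}
X_{pn}(K)/X_{p(n-r)}(K) \to R_r(K)^{p-1}.
\end{equation}
We call the image of $\chi \in X_{pn}(K)$
its \textbf{coordinate vector of level $n$}.

For a commutative $\F_p$-algebra $R$ we equip $R^{p-1}$
with the perfect bilinear form
$$
\langle b,a \rangle = \sum_{j=1}^{p-1} j\, b_{p-j}\, a_j.
$$
\end{Construction}

\begin{Corollary}\label{pairing}
Let $r \ge 1$ and $n \ge 11r$.
Let $\chi_l \in X_{pn}(K)$ and $\chi'_l \in X_{p(n+1)}(K)$
be finitely many characters,
with coordinate vectors $b^{(l)}, a^{(l)} \in R_r(K)^{p-1}$
of levels $n$ and $n+1$, respectively.
Then
$$
\sum_l \chi_l \cup \chi'_l \in \supp_{p(2n-r)}(K)
\quad \Longleftrightarrow \quad
\sum_l \langle b^{(l)}, a^{(l)} \rangle = 0.
$$
\end{Corollary}

\begin{proof}
Put $m = p(n+1)$ and $v = p(2n - r)$.
As $n \ge 4r + 7$, we have $7m/4 \le v \le 2m$.
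Represent $\chi_l$ and $\chi'_l$ by reduced elements $g_l$ and $f_l$.
Up to additive constants in $k$,
$$
g_l = \sum_{i=1}^{p-1} (b_i^{(l)})^p\, t^{i - pn},
\qquad
f_l = \sum_{j=1}^{p-1} (a_j^{(l)})^p\, t^{j - p(n+1)},
$$
with suitable lifts of the coordinates to $O_K$.
The constants, and the pairs $(i,j)$ with $i + j \ne p$,
contribute exact differentials to $g_l\,df_l$.
Hence
$$
\sum_l g_l\,df_l \equiv y^p\, t^{-2pn}\, dt/t \pmod{dK},
\qquad \textnormal{where } y = \sum_l \langle b^{(l)}, a^{(l)} \rangle \in O_K.
$$
All exponents in $y^p t^{-2pn}$ are divisible by $p$,
while all exponents in $t\,dh/dt$ are prime to $p$.
So the least degree of a differential in this congruence class
is $2pn - p \ord y$.
It is at most $v$ if and only if $\ord y \ge r$.
Apply Proposition~\ref{formula}(b).
\end{proof}

\section{Recovering the multiplication}\label{sec multiplication}

\begin{Lemma}\label{Malcev}
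Let $R$ and $R'$ be commutative $\F_p$-algebras
and let $\phi, \phi' \colon R^{p-1} \to (R')^{p-1}$ be additive maps.
Assume that
\begin{itemize}
\item[(a)]
$\sum_l \langle b^{(l)}, a^{(l)} \rangle = 0$ implies
$\sum_l \langle \phi(b^{(l)}), \phi'(a^{(l)}) \rangle = 0$,
for all finite families; and
\item[(b)]
there are $b,a$ such that $\langle b,a \rangle = 1$
and $\langle \phi(b),\phi'(a) \rangle$ is a unit.
\end{itemize}
Then there is a ring homomorphism $\theta \colon R \to R'$
such that $\phi$ and $\phi'$ are $\theta$-semilinear.
Both of them map bases to bases,
so each of them determines $\theta$.
\end{Lemma}

\begin{proof}
By (a), the rule
$\lambda(\langle b,a \rangle) = \langle \phi(b),\phi'(a) \rangle$
defines an additive map $\lambda \colon R \to R'$.
By (b), $\lambda(1)$ is a unit.
Put $\theta = \lambda(1)^{-1}\lambda$.

Let $(e_i)$ and $(e'_j)$ be any two bases of $R^{p-1}$
with $\langle e_i,e'_j \rangle = \delta_{ij}$.
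Then
\begin{equation}\label{Gram}
\langle \phi(xe_i), \phi'(ye'_j) \rangle = \lambda(1)\,\theta(xy)\,\delta_{ij},
\qquad x,y \in R.
\end{equation}
For $x = y = 1$ this matrix is invertible,
so $(\phi(e_i))$ and $(\phi'(e'_j))$ are bases.
Taking $y = 1$ we now get $\phi(xe_i) = \theta(x)\phi(e_i)$,
and taking $x = 1$ we get $\phi'(ye'_j) = \theta(y)\phi'(e'_j)$.
Substitution into \eqref{Gram} gives $\theta(xy) = \theta(x)\theta(y)$.
\end{proof}

For the rest of this section $K$ and $L$ are local fields of characteristic $p$.

\begin{Proposition}\label{theta}
Let $\beta \colon N_L \to N_K$ be a filtered homomorphism.
There is a unique map $\theta \colon O_K \to O_L$ with the following property:
\begin{itemize}
\item[$(*)$]
Let $r \ge 1$, $n \ge 11r$, and $a \in O_K$.
Let $f \in K$ and $f',f'' \in L$ be of degree at most $pn$,
such that $\chi_{f'} = \beta^*\chi_f$ and $\chi_{f''} = \beta^*\chi_{a^p f}$.
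Then
$$
\deg\big(df'' - \theta(a)^p\, df'\big) \le p(n - r).
$$
\end{itemize}
It extends to an embedding of fields $\theta \colon K \to L$
such that $\ord_L \circ \theta = \ord_K$.
If $\beta$ is an isomorphism, then so is $\theta$.
\end{Proposition}

\begin{proof}
Fix a uniformizer $t$ of $K$ and a uniformizer of $L$.
Let $n \ge 11r$.
As $\beta^*$ preserves Swan conductors,
it induces via \eqref{coordinate map} an injective additive map
$$
\phi_{n,r} \colon R_r(K)^{p-1} \to R_r(L)^{p-1}.
$$
For a fixed $n$ these maps are compatible with the reductions
$R_r \onto R_{r'}$, for $r' \le r$.

\subdemoinfo{Part A}
{The maps $\phi_{n,r}$ and $\phi_{n+1,r}$
satisfy the assumptions of Lemma~\ref{Malcev}.}
Assumption (a) follows from Lemma~\ref{primitives}(c)
and from Corollary~\ref{pairing}, applied to both $K$ and $L$.

To verify (b), put $g = t^{p-1-pn}$ and $f = t^{1 - p(n+1)}$.
The coordinate vectors $b$ of $\chi_g$ and $a$ of $\chi_f$,
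of levels $n$ and $n+1$, satisfy $\langle b,a \rangle = 1$.
We have $g\,df = t^{-2pn}dt/t$.
So Proposition~\ref{formula}(a), with $m = p(n+1)$ and $h = 0$,
gives a primitive $c$ of $(\chi_g,\chi_f)$ that vanishes on $G_K^{w+}$
for $w = 2pn$, but for no $w$ with $p(2n-1) \le w < 2pn$.
By Lemma~\ref{primitives}(c),
the same is true of $c \circ \beta$ and $G_L^{w+}$.

Suppose that $\langle \phi_{n,r}(b), \phi_{n+1,r}(a) \rangle$ is not a unit.
Then its image in $R_1(L)$ is $0$.
By Corollary~\ref{pairing} with $r = 1$,
we have $\beta^*\chi_g \cup \beta^*\chi_f \in \supp_{p(2n-1)}(L)$.
So there is $\chi \in X(L)$ such that
$c \circ \beta + \chi$ vanishes on $G_L^{p(2n-1)+}$.
It follows that $\sw \chi = 2pn$.
This is a positive multiple of $p$, in contradiction to Remark~\ref{AS}.

\subdemoinfo{Part B}{Existence.}
Lemma~\ref{Malcev} gives a ring homomorphism
$\theta_r \colon R_r(K) \to R_r(L)$
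with respect to which both $\phi_{n,r}$ and $\phi_{n+1,r}$ are semilinear.
Each of these two maps determines $\theta_r$.
Hence $\theta_r$ does not depend on $n$,
and the $\theta_r$ are compatible with the reductions.
Let $\theta \colon O_K \to O_L$ be their inverse limit.

As $\phi_{n,r}$ is injective, so is $\theta_r$.
Thus $\theta_1(t) = 0$ and $\theta_2(t) \ne 0$,
which means that $\theta(t)$ is a uniformizer.
So $\theta$ preserves the valuation and extends to $K$.
If $\beta$ is an isomorphism, then $\phi_{n,r}$ is bijective.
Since it is semilinear and maps a basis to a basis,
$\theta_r$ is then bijective, for every $r$, and hence so is $\theta$.

In the situation of $(*)$,
the coordinate vector of $\chi_{a^p f}$ is $a$ times that of $\chi_f$.
Hence the coordinate vector of $\chi_{f''}$
is $\theta_r(a)$ times that of $\chi_{f'}$.
By Construction~\ref{coordinates}, this is the required inequality.

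\subdemoinfo{Part C}{Uniqueness.}
Let $a \in O_K$ and take $f = t^{1 - pn}$.
Elements $f',f''$ as in $(*)$ exist, by Remark~\ref{AS}.
As $\sw \chi_{f'} = \sw \chi_f = pn - 1$, Lemma~\ref{Swan} gives
\begin{equation}\label{top degree}
\deg df' = pn - 1.
\end{equation}
If $\tilde\theta$ also satisfies $(*)$, then
$(\theta(a) - \tilde\theta(a))^p df'$ has degree at most $p(n-r)$.
So $p \ord(\theta(a) - \tilde\theta(a)) \ge pr - 1$.
As $r$ is arbitrary, $\theta(a) = \tilde\theta(a)$.
\end{proof}

\begin{Corollary}\label{natural}
In Proposition~\ref{theta} let $\rho$ and $\rho'$
be automorphisms of $K^s$ and $L^s$
that restrict to automorphisms of the local fields $K$ and $L$.
They act on $N_K$ and $N_L$ by conjugation.
If $\beta(\rho' \gamma \rho'^{-1}) = \rho \beta(\gamma) \rho^{-1}$
for all $\gamma \in N_L$,
then $\rho' \circ \theta = \theta \circ \rho$ on $K$.
\end{Corollary}

\begin{proof}
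We have $\chi_{\rho f}(\gamma) = \chi_f(\rho^{-1}\gamma\rho)$,
and similarly for $\rho'$.
So if $a,f,f',f''$ are as in $(*)$,
then so are $\rho a, \rho f, \rho' f', \rho' f''$.
As $\rho'$ preserves the degrees of differentials,
$\rho'^{-1} \circ \theta \circ \rho$ satisfies $(*)$.
By the uniqueness it equals $\theta$.
\end{proof}

The last assertion of Proposition~\ref{theta} gives:

\begin{Theorem}\label{two step}
Two local fields $K$ and $L$ of characteristic $p$ are isomorphic
if and only if there is a filtered isomorphism $N_L \to N_K$.
\end{Theorem}

\begin{Example}\label{one step}
The first fundament is not enough.
If $k$ is algebraically closed, then, by Remark~\ref{AS},
$X(k((t))) = \bigoplus_{j > 0,\ p \nmid j} k\,t^{-j}$,
filtered by the degree.
So the dual filtered group $Q_{k((t))}$ depends only on $\dim_{\F_p} k$.
Thus it is the same for all countable algebraically closed fields $k$
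of characteristic $p$.
\end{Example}

\begin{Theorem}\label{equal characteristic}
Let $K$ and $L$ be local fields of characteristic $p$
and let $\alpha \colon G_L \to G_K$ be a filtered homomorphism.
Then $\alpha = \sigma^*$ for a unique admissible $\sigma \colon K^s \to L^s$.
\end{Theorem}

\begin{proof}
Let $E/K$ be a finite Galois extension
and let $E'$ be the fixed field of $\alpha^{-1}(G_E)$.
By Lemma~\ref{restriction}(b),
$E/K$ and $E'/L$ have the same ramification index $e$,
and $\alpha$ induces a filtered homomorphism $N_{E'} \to N_E$.
Let $\theta_E \colon E \to E'$ be the embedding
attached to it by Proposition~\ref{theta}.

\subdemoinfo{Part A}{$\theta_E$ extends $\theta_K$.}
Let $a \in O_K$, $r \ge 1$, $n \ge 11r$, and $f = t^{1-pn}$.
Choose $f',f'' \in L$ as in $(*)$.
The same four elements satisfy the assumptions of $(*)$ for $E$ and $E'$,
with $en$ and $er$ instead of $n$ and $r$.
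Let $\delta \ge 0$ be the constant of Lemma~\ref{different} for $E'/L$.
Then
$$
\deg_{E'}\big(df'' - \theta_E(a)^p df'\big) \le pe(n-r),
\qquad
\deg_{E'}\big(df'' - \theta_K(a)^p df'\big) \le pe(n-r) - \delta.
$$
By \eqref{top degree}, $\deg_{E'} df' = e(pn - 1) - \delta$.
Subtracting the two differentials we get
$$
p \ord_{E'}\big(\theta_E(a) - \theta_K(a)\big) \ge per - e - \delta.
$$
As $r$ is arbitrary, $\theta_E(a) = \theta_K(a)$.

\subdemoinfo{Part B}{Existence.}
Part A applies also with any finite Galois extension of $K$ as the base field.
Hence the $\theta_E$ are the restrictions of an embedding
$\sigma \colon K^s \to L^s$, which is admissible.
Let $\gamma \in G_L$.
Corollary~\ref{natural}, applied to $E$ and $E'$
with $\rho = \alpha(\gamma)$ and $\rho' = \gamma$,
gives $\gamma \circ \theta_E = \theta_E \circ \alpha(\gamma)$ on $E$.
Thus $\sigma^* = \alpha$.

\subdemoinfo{Part C}{Uniqueness.}
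Let $\tau$ be admissible with $\tau^* = \alpha$.
Then $\tau(E) \subseteq E'$, and $\ord_{E'} \circ \tau = \ord_E$,
because the ramification indices agree.
Let $a \in O_E$ and let $f \in E$ be of degree $pn - 1$.
We may apply $(*)$ with $f' = \tau(f)$ and $f'' = \tau(a)^p\tau(f)$.
It gives $p \ord_{E'}(\tau(a) - \theta_E(a)) \ge pr - 1$.
As $r$ is arbitrary, $\tau|_E = \theta_E$.
\end{proof}

\section{Mixed characteristic}\label{sec mixed}

For a local field $K$ of characteristic $0$
let $C_K$ be the completion of $K^s$
and let $\kappa_K \colon G_K \to \Z_p^\times$ be the cyclotomic character.
The group $\kappa_K(G_K^0)$ is infinite.

\begin{Remark}\label{tools}
We use the following results.
In (a) and (b), $K_\infty/K$ is a Galois extension
with infinite inertia group,
whose Galois group is isomorphic to an open subgroup of $\Z_p^\times$.
By Remark~\ref{ramification}(c) its ramification groups are open.
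Let $\psi$ be its Herbrand function.

(a)
(\cite[Sections 2 and 3]{Wi})
The field of norms $\bK$ of $K_\infty/K$ is a local field of characteristic $p$.
The group $G_K$ acts on $\bK^s$, preserving $\bK$ and its valuation.
This action identifies $G_{K_\infty}$ with $G_\bK$, and
$G_\bK^{\psi(v)} = G_K^v \cap G_{K_\infty}$ for all $v \ge 0$.

(b)
(\cite[Section 4]{Wi}, in present-day language)
The completions of $K_\infty$ and $K^s$ are perfectoid fields.
Their tilts are, $G_K$-equivariantly,
the completion of the perfect closure of $\bK$
and the completion of $\bK^s$, respectively.

(c)
(\cite[Section 3, in particular Example 3.16]{BMS})
Let $F$ be a perfectoid field of characteristic $0$,
with tilt $F^\flat = \varprojlim_{x \mapsto x^p} F$
and projection $x \mapsto x^\sharp$ from $F^\flat$ to $F$.
There is a natural surjective ring homomorphism
$\Theta_F \colon W(O_{F^\flat}) \to O_F$ with $\Theta_F([x]) = x^\sharp$.
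If $\eps \in F^\flat$ satisfies $\eps^\sharp = 1$ and $(\eps^{1/p})^\sharp \ne 1$,
then $\Ker \Theta_F$ is generated by
$\xi(\eps) = \sum_{i=0}^{p-1} [\eps^{i/p}]$.

(d)
(\cite[Section 3.3, Theorems 1 and 2]{Ta})
The fixed field of $G_K$ in $C_K$ is $K$.
If $\eta \colon G_K \to \Z_p^\times$ is a homomorphism with $\eta(G_K^0)$ infinite,
and $x \in C_K$ satisfies $\gamma x = \eta(\gamma)x$ for all $\gamma \in G_K$,
then $x = 0$.
\end{Remark}

\begin{Lemma}\label{untilt}
Let $K$ and $L$ be local fields of characteristic $0$
and residue characteristic $p$.
Let $K_1/K$ and $L_1/L$ be Galois extensions
whose completions $F$ and $F'$ are perfectoid,
with $\mu_{p^\infty} \subseteq K_1$.
Let $\alpha \colon \Gal(L_1/L) \to \Gal(K_1/K)$ be filtered,
and let $\tau \colon F^\flat \to F'^\flat$ be an embedding of valued fields
such that $\gamma \circ \tau = \tau \circ \alpha(\gamma)$ for all $\gamma$.

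Then there is an embedding of valued fields $\sigma \colon F \to F'$
such that $\gamma \circ \sigma = \sigma \circ \alpha(\gamma)$ for all $\gamma$.
If $\tau$ is an isomorphism, then so is $\sigma$.
\end{Lemma}

\begin{proof}
Choose $\eps \in F^\flat$ as in Remark~\ref{tools}(c) and put $\eps' = \tau(\eps)$.
Then $\eps'$ and $\eps'^\sharp$ are principal units, and $\eps' \ne 1$.
Put $\eta = \kappa_K \circ \alpha$.
We have $\gamma\eps' = \eps'^{\eta(\gamma)}$.
As $\sharp$ is continuous, multiplicative, and equivariant,
$x = \log \eps'^\sharp \in F' \subseteq C_L$ satisfies
$\gamma x = \eta(\gamma) x$.
Since $\alpha$ is filtered, $\eta$ has an infinite image on the inertia group.
By Remark~\ref{tools}(d), $x = 0$.
So $\eps'^\sharp$ is a root of unity of $p$-power order.

As $\eps' \ne 1$, there is a least $j \in \Z$
such that $(\eps'^{p^j})^\sharp = 1$.
Composing $\tau$ with the automorphism $y \mapsto y^{p^j}$ of $F'^\flat$,
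which commutes with the Galois action,
we may assume that $j = 0$.
Then $W(\tau)$ maps the generator $\xi(\eps)$ of $\Ker \Theta_F$
to the generator $\xi(\eps')$ of $\Ker \Theta_{F'}$.
Hence it induces an equivariant ring homomorphism $O_F \to O_{F'}$,
bijective if $\tau$ is.
This homomorphism is local,
because in both rings the maximal ideal is the radical of $(p)$.
Invert $p$ to obtain $\sigma$.
\end{proof}

We come to the main result.

\begin{Theorem}\label{main}
Let $K$ and $L$ be complete discrete valuation fields
with perfect residue fields of positive characteristic.
Then $\sigma \mapsto \sigma^*$ is a bijection
from the set of admissible embeddings $K^s \to L^s$
onto the set of filtered homomorphisms $G_L \to G_K$.
\end{Theorem}

\begin{proof}
The map is well defined by Lemma~\ref{easy direction}.
Let $\alpha \colon G_L \to G_K$ be filtered.
By Lemma~\ref{characteristic} and Theorem~\ref{equal characteristic}
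we may assume that both fields have characteristic $0$
and residue characteristic $p$, and that $\ord_K(p) = \ord_L(p)$.

\subdemoinfo{Part A}{Existence.}
Put $K_\infty = K(\mu_{p^\infty})$
and let $L_\infty$ be the fixed field of $\alpha^{-1}(G_{K_\infty})$.
By Lemma~\ref{restriction}(a),
$L_\infty/L$ is also an extension as in Remark~\ref{tools},
with the same Herbrand function as $K_\infty/K$.
Let $\bK$ and $\bL$ be the two fields of norms.
By Lemma~\ref{restriction}(a) and Remark~\ref{tools}(a),
$\alpha$ restricts to a filtered homomorphism $G_\bL \to G_\bK$.
By Theorem~\ref{equal characteristic}
this restriction is $\tau^*$ for a unique admissible
$\tau \colon \bK^s \to \bL^s$.

Let $\gamma \in G_L$ and put $\tau' = \gamma^{-1} \circ \tau \circ \alpha(\gamma)$.
Then $\tau'$ is admissible, and for every $g \in G_\bL$
$$
\tau' \circ \alpha(g)
= \gamma^{-1} \circ \tau \circ \alpha(\gamma g \gamma^{-1}) \circ \alpha(\gamma)
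= \gamma^{-1} \circ (\gamma g \gamma^{-1}) \circ \tau \circ \alpha(\gamma)
= g \circ \tau'.
$$
By the uniqueness, $\tau' = \tau$.
Thus $\tau$ is $G_L$-equivariant.
By Remark~\ref{tools}(b) it extends to an equivariant embedding
$C_K^\flat \to C_L^\flat$.

Lemma~\ref{untilt} now gives an equivariant embedding of valued fields
$\sigma \colon C_K \to C_L$.
By Remark~\ref{tools}(d), $\sigma(K) \subseteq L$,
and hence $\sigma(K^s) \subseteq L^s$.
As $\sigma(p) = p$ and $\ord_K(p) = \ord_L(p)$,
the restriction of $\sigma$ to $K^s$ is admissible.
It induces $\alpha$.

\subdemoinfo{Part B}{Uniqueness.}
Let $\sigma_1$ and $\sigma_2$ be admissible,
with $\sigma_1^* = \sigma_2^* = \alpha$.
There is $u \in \Z_p^\times$ such that
$\sigma_2(\zeta) = \sigma_1(\zeta)^u$ for all $\zeta \in \mu_{p^\infty}$.
For every $j \ge 1$ choose an integer $u_j \equiv u \pmod{p^j}$.

Let $E/K$ be a finite Galois extension,
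let $E'$ be the fixed field of $\alpha^{-1}(G_E)$, and let $a \in E^\times$.
If $b^{p^j} = a$, then $\sigma_2(b)/\sigma_1(b)^{u_j}$ is fixed by $G_{E'}$.
Hence $\sigma_2(a)/\sigma_1(a)^{u_j}$ is a $p^j$-th power in $E'$.
For $a = p$ this shows that $p^j$ divides $(1 - u)\ord_{E'}(p)$ for every $j$.
So $u = 1$, and we may take $u_j = 1$.
Therefore, for every $a$, the element $\sigma_2(a)/\sigma_1(a)$ lies in
$\bigcap_j (E'^\times)^{p^j}$,
which is the group of Teichm\"uller representatives.
If $a$ is a principal unit, so is this element, and hence it is $1$.
The principal units generate the field $E$.
Thus $\sigma_1 = \sigma_2$.
\end{proof}

\begin{Corollary}\label{Isom}
Let $K$ and $L$ be local fields.
The isomorphisms $K \to L$ correspond bijectively
to the filtered isomorphisms $G_L \to G_K$,
taken up to inner automorphisms of $G_K$.
\end{Corollary}

\begin{proof}
If $\alpha$ is a filtered isomorphism,
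write $\alpha = \sigma^*$ and $\alpha^{-1} = \tau^*$.
Then $\sigma \circ \tau$ and $\tau \circ \sigma$ induce the identity maps,
so they are identities, by the uniqueness in Theorem~\ref{main}.
Hence $\sigma$ restricts to an isomorphism $K \to L$.
Conversely, an isomorphism $K \to L$ extends to an isomorphism $K^s \to L^s$,
uniquely up to an element of $G_K$,
and this element changes the induced isomorphism of groups
by the corresponding inner automorphism.
\end{proof}

\begin{Example}\label{inertia}
The inertia group $I$ of $\Q_p$ is, with its filtration,
the absolute Galois group of the local field $K = W(\bar\F_p)[1/p]$.
An admissible automorphism of $K^s$ is continuous, so it fixes $\Q_p$
and is determined by its restriction to the dense subfield $\Q_p^s$.
Every element of $G_{\Q_p}$ is such a restriction.
Thus, by Theorem~\ref{main},
conjugation identifies $G_{\Q_p}$
with the group of all filtered automorphisms of $I$.
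\end{Example}

Finally, the field itself is seen in a small quotient of its Galois group.
Let $G'''$ denote the third derived subgroup of a profinite group $G$.

\begin{Theorem}\label{three step}
Two local fields $K$ and $L$ are isomorphic if and only if
there is a filtered isomorphism
$\alpha \colon G_L/G_L''' \to G_K/G_K'''$.
\end{Theorem}

\begin{proof}
Only the sufficiency needs a proof.
By Lemma~\ref{characteristic} the two fields have the same characteristic
and the same residue characteristic.
In characteristic $p$, the map $\alpha$ induces
a filtered isomorphism $N_L \to N_K$,
and Theorem~\ref{two step} applies.

In characteristic $0$ put $K_\infty = K(\mu_{p^\infty})$
and let $L_\infty$ be the abelian extension of $L$
that corresponds to it under $\alpha$.
As in the proof of Theorem~\ref{main}
we have fields of norms $\bK$ and $\bL$.
Since $K_\infty/K$ is abelian and $N_\bK$ is metabelian,
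$N_\bK$ is a quotient of $G_{K_\infty}/G_K'''$;
similarly for $L$.
So $\alpha$ induces an isomorphism $\beta \colon N_\bL \to N_\bK$.
It is filtered, by Lemma~\ref{restriction}(a) and Remark~\ref{tools}(a),
and it carries the conjugation by $\gamma \in G_L/G_L'''$
to the conjugation by $\alpha(\gamma)$.

By Proposition~\ref{theta} and Corollary~\ref{natural}
there is an isomorphism $\bK \to \bL$,
equivariant with respect to the filtered isomorphism
$\Gal(L_\infty/L) \to \Gal(K_\infty/K)$.
By Remark~\ref{tools}(b) and Lemma~\ref{untilt},
the completions of $K_\infty$ and $L_\infty$
are equivariantly isomorphic as valued fields.
By Remark~\ref{tools}(d) their fixed fields are $K$ and $L$.
Hence $K \cong L$.
\end{proof}

\begin{thebibliography}{BMS}

\bibitem[A1]{A1}
V.~Abrashkin.
\emph{Ramification filtration of the Galois group of a local field},
Proceedings of the St.~Petersburg Mathematical Society III,
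Amer. Math. Soc. Transl. Ser.~2 \textbf{166}, 35--100 (1995).

\bibitem[A2]{A2}
V.~Abrashkin.
\emph{On a local analogue of the Grothendieck conjecture},
Internat. J. Math. \textbf{11}, 133--175 (2000).

\bibitem[A3]{A3}
V.~Abrashkin.
\emph{Modified proof of a local analogue of the Grothendieck conjecture},
J. Th\'eor. Nombres Bordeaux \textbf{22}, 1--50 (2010).

\bibitem[BMS]{BMS}
B.~Bhatt, M.~Morrow, P.~Scholze.
\emph{Integral $p$-adic Hodge theory},
Publ. Math. IH\'ES \textbf{128}, 219--397 (2018).

\bibitem[FF]{FF}
L.~Fargues and J.-M.~Fontaine.
\emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique},
Ast\'erisque \textbf{406}, 2018.

\bibitem[Ha]{Ha}
D.~Haran.
\emph{Fundaments of epimorphisms of profinite groups},
\texttt{arXiv}, 2025.

\bibitem[Hy]{Hy}
S.-H.~Hyeon.
\emph{The $m$-step solvable anabelian geometry of mixed-characteristic local fields},
\texttt{arXiv}, 2024.

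\bibitem[JR]{JR}
M.~Jarden and J.~Ritter.
\emph{On the characterization of local fields by their absolute Galois groups},
J. Number Theory \textbf{11}, 1--13 (1979).

\bibitem[Mal]{Mal}
A.I.~Mal'cev.
\emph{On a correspondence between rings and groups},
Mat. Sbornik \textbf{50}, 257--266 (1960).

\bibitem[Mar]{Mar}
M.A.~Marshall.
\emph{Ramification groups of abelian local field extensions},
Canad. J. Math. \textbf{23}, 271--281 (1971).

\bibitem[Mo]{Mo}
S.~Mochizuki.
\emph{A version of the Grothendieck conjecture for $p$-adic local fields},
Internat. J. Math. \textbf{8}, 499--506 (1997).

\bibitem[Mu1]{Mu1}
T.~Murotani.
\emph{Anabelian geometry of complete discrete valuation fields
and ramification filtration},
RIMS Preprint \textbf{1945}, revised 2022.

\bibitem[Mu2]{Mu2}
T.~Murotani.
\emph{Geometric properties of homomorphisms between the absolute Galois groups
of mixed-characteristic complete discrete valuation fields
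with perfect residue fields},
\texttt{arXiv:2208.11259}.

\bibitem[Se]{Se}
J.-P.~Serre.
\emph{Local Fields},
GTM \textbf{67}, Springer-Verlag, 1979.

\bibitem[Ta]{Ta}
J.~Tate.
\emph{$p$-divisible groups},
Proceedings of a Conference on Local Fields (Driebergen, 1966),
158--183, Springer, 1967.

\bibitem[Wi]{Wi}
J.-P.~Wintenberger.
\emph{Le corps des normes de certaines extensions infinies de corps locaux;
applications},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16}, 59--89 (1983).

\end{thebibliography}
\end{document}
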